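\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\hgt}{{\rm ht}}
\newcommand{\wt}[1]{\overline{#1}}
\newcommand{\mca}[1]{\mathcal{#1}}
\newcommand{\mfr}[1]{\mathfrak{#1}}
\newcommand{\msc}[1]{\mathscr{#1}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Genuine Whittaker coefficients at primes]{Whittaker coefficients of genuine automorphic forms at primes, and Kubota's theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
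\subjclass[2010]{Primary 11F30; Secondary 11F27, 11F70, 11L20}
\keywords{covering groups, Whittaker coefficients, theta functions, Gauss sums, sums over primes}

\begin{abstract}
We study the Whittaker coefficients of genuine automorphic forms on the $n$-fold cover of $\SL_2$, for any $n\geq 2$ and any number field containing the $n$-th roots of unity. For every square-integrable form, cuspidal or not, we prove that the coefficients cancel over primes with a power saving. We also prove that they are orthogonal to every bounded multiplicative function. No Hecke theory and no bound for individual coefficients is used.

As an application, the coefficients at primes of Kubota's theta function of any degree cancel with a power saving. In degree four, Patterson's conjecture predicts these coefficients up to sign, and we deduce from it that the signs are equidistributed.
\end{abstract}

\maketitle
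\tableofcontents

\section{Introduction}

Let $F$ be a number field and let $O$ be a ring of $S$-integers of $F$. For a Hecke eigenform on $\GL_2$ over $F$, the uniqueness of local Whittaker models implies that the Fourier coefficients are multiplicative. Their behaviour at primes is then governed by an $L$-function.

Now assume that $F$ contains the group $\mu_n$ of $n$-th roots of unity, and consider genuine forms on the $n$-fold cover of $\SL_2$. Here uniqueness fails in general \cite{KP}. The extent of its failure for Iwahori-spherical representations is computed in \cite{GGK} from the Gelfand--Graev module. The global consequence is that the Hecke eigenvalues do not determine the coefficients at primes, and there is no Euler product with which to study them.

The basic example is Kubota's theta function \cite{Kub}. Its $m$-th coefficient is
\begin{equation} \label{E:tau}
\tau(m,\Psi)=|m|^{1/2n}\cdot \underset{s=1/n}{\rm Res}\ \sum_{c} \frac{g(m,c)\Psi(c)}{|c|^{1+s}},
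\end{equation}
where $g(m,c)$ is a Gauss sum of order $n$ and $\Psi$ is a congruence weight; see \S\ref{S:theta}. For $n=3$, Patterson \cite{Pat77} showed that the coefficient at a prime $\pi$ is a cubic Gauss sum. Its cancellation over primes is the theorem of Heath-Brown and Patterson \cite{HP}, and an asymptotic formula was recently obtained in \cite{Ope}. For $n=4$, Patterson conjectured that $\tau(\pi,\Psi)^2$ is proportional to a quartic Gauss sum, which leaves a sign undetermined; see \cite{EP, FG, dFDH}. For $n=6$ there are conjectures and computations \cite{CFH, BH}. For general $n$ there is not even a conjectural formula.

For cusp forms, cancellation over primes was proved by Duke and Iwaniec \cite{DI} for $n=2$ over $\Q$, and by Dunn \cite{Dun} for $n=3$ over $\Q(\sqrt{-3})$. We know of no such result in the literature for a cover of degree $n\geq 4$, either for cusp forms or for theta functions. The papers \cite{Pat87, DDHL} treat higher Gauss sums over primes, which is a different question once $n\geq 4$.

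In this paper we consider the following problems, for all $n$ and all $F$.
\begin{enumerate}
\item[(P1)] Prove that the Whittaker coefficients of a genuine form cancel over primes.
\item[(P2)] Decide whether these coefficients can correlate with any Euler product.
\item[(P3)] Apply the answers to the coefficients \eqref{E:tau}, and to the signs left open by Patterson's conjecture.
\end{enumerate}

\subsection{Main results}
In \S\ref{S:Pre} we introduce, for $0<\kappa\leq 1/2$, a space $\msc{A}_\kappa$ of genuine functions. It is defined by a growth condition only. Every square-integrable genuine automorphic form lies in some $\msc{A}_\kappa$. One can take $\kappa=1/2$ for cusp forms and $\kappa=1/2n$ for theta functions.

To $\phi\in\msc{A}_\kappa$ and a test function $V$ we attach the sequence $\lambda_X(m)$, $m\in O$, of Whittaker coefficients of $\phi$, weighted by $V$ so that $m$ has norm about $X$; see \eqref{D:lambda}. It is normalized so that
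$$\sum_m|\lambda_X(m)|^2\ll X.$$
The Cauchy--Schwarz inequality bounds the first sum in the next theorem by $X(\log X)^{1/2}$. Our answer to (P1) is as follows.

\begin{thm}[Theorem \ref{T:main}]
Let $n\geq 2$ and $\phi\in\msc{A}_\kappa$. Put $\delta=\kappa/(6+28\kappa)$. Then
$$\sum_{m}\Lambda(m)\lambda_X(m)\ll X^{1-\delta+\eps}\quad\text{and}\quad \sum_{m}\mu(m)\lambda_X(m)\ll X^{1-\delta+\eps}.$$
In particular, one may take $\delta=1/40$ for every genuine cusp form.
\end{thm}

For a cusp form on the linear group, the analogous bound amounts to a zero-free half-plane for its $L$-function. Here $\phi$ need not be an eigenfunction of any operator. The cancellation comes from genuineness alone, and the same is true of our answer to (P2).

\begin{thm}[Theorem \ref{T:mult}]
Let $n\geq2$ and $\phi\in\msc{A}_\kappa$. Uniformly for all multiplicative functions $f$ on ideals with $|f|\leq 1$, one has $\sum_m f(m)\lambda_X(m)=o(X)$.
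\end{thm}

Both theorems rest on two estimates. In \S\ref{S:bil} we bound the bilinear sums $\sum\alpha_a\beta_b\lambda_X(ab)$ for $a$ of norm up to $X^{1/3}$. In \S\ref{S:lin} we bound the linear sums $\sum_b\lambda_X(ab)$ on average over $a$ of norm up to $X^{3/4}$. These two ranges overlap in the way that Heath-Brown's identity requires, and we combine them in \S\ref{S:primes}.

The plan follows \cite{DI} and \cite{Dun}. In particular, the use of the circle method and Voronoi summation for the bilinear sums is due to Duke and Iwaniec. The use of a large sieve for residue symbols to take the linear sums past $X^{2/3}$ is due to Dunn. Two things are different here. First, we keep the bilinear sum as an $L^2$-norm and use only orthogonality in the numerator of the Farey fraction. No Kloosterman sums occur, and the degree and the field play no role. Second, the constant terms are carried along, and they are controlled by the vanishing of Gauss sums. This is what allows theta functions.

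In \S\ref{S:theta} we turn to (P3).

\begin{thm}[Theorem \ref{T:theta}]
Let $n\geq 3$. For every $\Psi$ and every test function $V$, one has
$$\sum_{\pi\ {\rm prime}}\tau(\pi,\Psi)\,V(\pi/[X])\ll X^{1-\frac{1}{12n+28}+\eps}.$$
\end{thm}

Here $[X]$ is a scalar of norm $X$, and $V$ may include any congruence condition at $S$ and any angular character. For $n=4$ we deduce in Corollary \ref{C:quartic} that Patterson's conjecture implies the equidistribution of the coefficients at primes on a circle. That corollary is the only conditional statement in the paper.

These results fall short of determining the coefficients. We evaluate no individual $\tau(\pi,\Psi)$, we give no lower bound for their size at primes, and we treat only rank one. For $n=3$ our exponent for the theta function is weaker than the known one.

\section{Preliminaries} \label{S:Pre}

\subsection{$S$-integers}
Let $n\geq2$ and $\mu_n\subset F$. Let $S$ be a finite set of places containing the archimedean places, the places dividing $n$ and the places ramified over $\Q$. We assume that the ring $O$ of $S$-integers is a principal ideal domain. Write
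$$F_S=\prod_{v\in S}F_v,\qquad |x|=\prod_{v\in S}|x|_v,\qquad \Delta(x)=\prod_{v\in S}\max(1,|x|_v),$$
with normalized absolute values. For $0\ne c\in O$ one has $|c|=\#(O/cO)$, and we use the same notation for the norm of an ideal.

Let $\psi$ be the restriction to $F_S$ of the standard character of $\A/F$. Then $O$ is a discrete cocompact subgroup of $F_S$, and it is its own dual with respect to $\psi$. We give $F_S/O$ volume one. Note that $\Delta^{-2}$ is integrable on $F_S$.

For $R>0$, let $[R]\in F_S^\times$ have all archimedean components equal to $R^{1/[F:\Q]}$ and all finite components equal to $1$. Thus $|[R]|=R$. For $x\in F_S$ we write
\begin{enumerate}
\item[--] $x\preceq R$ if $x/[R]$ lies in a compact subset of $F_S$,
\item[--] $x\approx R$ if $x/[R]$ lies in a compact subset of $F_S^\times$.
\end{enumerate}
These compact sets, like implied constants, depend only on the fixed data. The letter $\eps$ denotes an arbitrarily small positive number, which may change from line to line.

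\begin{lm} \label{L:geom}
The following holds.
\begin{enumerate}
\item[(i)] For a compact set $\Omega\subset F_S$ and any $u\in F_S^\times$, one has $\#(O\cap u\Omega)\ll 1+|u|$.
\item[(ii)] Every nonzero ideal has a generator $a\approx|a|$. For $R\geq1$, it has $O(1)$ generators $\approx R$ and $O((\log 2R)^{\# S})$ generators $\preceq R$.
\item[(iii)] If $C$ is large, then for every $z\in F_S$ there are coprime $c,r\in O$ with $c\ne0$, $c\preceq C$ and $cz-r\preceq 1/C$.
\end{enumerate}
\end{lm}
\begin{proof}
By the unit theorem, the absolute values of $O^\times$ form a lattice in the norm one hyperplane. Hence every $u\in F_S^\times$ is a unit times an element $\approx|u|$. This gives (i) and (ii).

For (iii), Minkowski's theorem for $O^2\subset F_S^2$ gives a nonzero pair $(c,r)$ with the two bounds. If $c=0$, then $r\preceq 1/C$, which forces $r=0$ for large $C$. So $c\neq 0$. We divide by a greatest common divisor $e\approx|e|$. Since $1/e\preceq 1$, the bounds are preserved.
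\end{proof}

We fix a set $\mca{N}$ containing one generator $a\approx|a|$ of each nonzero ideal. A function of ideals, such as $\Lambda$ or $\mu$, is evaluated at an element through the ideal that it generates.

Every nonzero ideal is uniquely a product of a squarefree ideal and a powerful ideal which are coprime. We call the second factor its \emph{powerful part}. There are $O(P^{1/2})$ powerful ideals of norm at most $P$.

\subsection{Covering groups}
Let $\wt{G}$ be the $n$-fold metaplectic cover of $\SL_2(F_S)$, and let $\wt{G}_\A$ be the adelic cover. We fix an embedding $\mu_n\hookrightarrow\C^\times$ and use it to define genuine functions. Let $x(z)$ and $x^-(z)$ be the canonical lifts of the upper and lower unipotent matrices. Let $h(u)$ and $w$ be the Steinberg lifts of ${\rm diag}(u,u^{-1})$ and $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. At each place one has
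\begin{equation} \label{E:St}
h(u)h(u')=(u,u')_v\,h(uu'),\qquad w^{-1}x(z)=x(-1/z)\,h(1/z)\,x^-(1/z).
\end{equation}
The Hilbert symbol is normalized so that $\prod_{v\mid c}(c,r)_v$ is the $n$-th power residue symbol $\leg{r}{c}$, for coprime $r,c\in O$. We put $\leg{r}{c}=0$ if $r$ and $c$ are not coprime.

The cover splits over $\SL_2(F)$ and over $K^S=\prod_{v\notin S}\SL_2(O_v)$. This gives Kubota's lift of $\Gamma=\SL_2(O)$ to $\wt{G}$. By strong approximation, genuine functions on $\Gamma\backslash\wt{G}$ are the same as genuine functions on $\SL_2(F)\backslash\wt{G}_\A/K^S$.

\begin{lm} \label{L:Kub}
Let $\phi$ be a genuine function on $\Gamma\backslash\wt{G}$. Let $r,c\in O$ be coprime, with $c\ne0$ and $r\bar r\equiv1 \bmod c$. Then
$$\phi\big(x(r/c)g\big)=\leg{-r}{c}\,\phi\big(x(-\bar r/c)\,h(c)^{-1}w^{-1}g\big).$$
\end{lm}
\begin{proof}
View $\phi$ adelically and multiply its argument on the left by $w^{-1}x(-r/c)\in\SL_2(F)$. The component at $S$ becomes $w^{-1}g$. At $v\notin S$ with $v\nmid c$, the component lies in $\SL_2(O_v)$. At $v\mid c$, by \eqref{E:St}, it lies in $(c,-r)_v\,x(c/r)h(c)\SL_2(O_v)$.

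Now multiply on the left by $h(c)^{-1}\in\SL_2(F)$. The component at $v\mid c$ becomes $x(1/rc)$, which equals $x(\bar r/c)$ modulo $\SL_2(O_v)$. Multiplying on the left by $x(-\bar r/c)\in\SL_2(F)$ gives the formula.
\end{proof}

\subsection{Genuine functions of small growth}
Write $g\in\wt{G}$ as $x(z)h(u)k$, with $k$ in the preimage of the standard maximal compact subgroup. Put
$$H(g)=|u|^2,\qquad \hgt(g)=\max_{\gamma\in\Gamma}H(\gamma g).$$
By reduction theory, $\hgt$ is bounded below.

\begin{dfn}
Let $0<\kappa\leq1/2$. The space $\msc{A}_\kappa$ consists of the smooth genuine functions $\phi$ on $\Gamma\backslash\wt{G}$ which are fixed by an open subgroup at the finite places of $S$, and for which
$$D\phi\ll_D\hgt^{1/2-\kappa}$$
for every archimedean right derivative $D$.
\end{dfn}

An automorphic form differs from its constant term by a rapidly decreasing function. It is square-integrable if and only if its exponents are strictly smaller than that of $H^{1/2}$; see \cite[I.2.12, I.4.11]{MW}. Hence every square-integrable genuine automorphic form lies in some $\msc{A}_\kappa$, once $S$ is large enough. Cusp forms lie in $\msc{A}_{1/2}$.

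All of our estimates depend on $\phi$ only through its level and finitely many of the seminorms $\sup|D\phi|/\hgt^{1/2-\kappa}$. For $m\in O$, the Whittaker coefficient of $\phi$ is
$$W_m(g)=\int_{F_S/O}\phi(x(z)g)\psi(-mz)\,dz.$$

\begin{lm} \label{L:ms}
For $\phi\in\msc{A}_\kappa$, one has $\sum_{m\in O}|W_m(g)|^2\ll 1+H(g)^{1-2\kappa}$.
\end{lm}
\begin{proof}
Put $\sigma=1-2\kappa$ and $H=H(g)$. By Parseval's identity, it suffices to bound the integral of $\hgt(x(z)h(u))^\sigma$ over $F_S/O$, where $|u|^2=H$. One has
$$\hgt(g)^\sigma\leq 1+\sum_\gamma H(\gamma g)^\sigma\,\mathbf{1}_{H(\gamma g)>1},$$
where $\gamma$ runs over $\Gamma$ modulo its upper triangular subgroup. The identity coset contributes at most $H^\sigma$. If $\gamma$ has bottom row $(c,d)$ with $c\neq0$, then
$$H(\gamma x(z)h(u))^{-1}\asymp|c|^2H\,\Delta\big((z+d/c)/u^2\big)^2.$$
We unfold the sum over $d$ and substitute $z+d/c=u^2z'$. These cosets contribute
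$$\ll H\int_{F_S}\ \sum_{c\in\mca{N},\ |c|^2H\Delta(z')^2\ll1}|c|\,\big(|c|^2H\Delta(z')^2\big)^{-\sigma}dz'\ll\int_{F_S}\Delta(z')^{-2}dz'\ll1,$$
because $\sigma<1$.
\end{proof}

From now on $X$ is a large parameter. We call a quantity \emph{negligible} if it is $O(X^{-N})$ for every $N$.

\begin{lm} \label{L:trunc}
Let $\phi\in\msc{A}_\kappa$. Let $g=h(u)k$, with $k$ in a fixed compact set and $X^{-2}\leq|u|^2\leq X^2$. Then:
\begin{enumerate}
\item[(i)] $W_0(g)\ll1+|u|^{1-2\kappa}$;
\item[(ii)] the sum of $|W_m(g)|$ over those $m$ which do not satisfy $mu^2\preceq X^\eps$ is negligible;
\item[(iii)] $\sum_{m\ne0}|W_m(g)|^2\ll X^\eps$.
\end{enumerate}
\end{lm}
\begin{proof}
The right translates of $\phi$ by $k$ have bounded level and seminorms, so we may take $k=1$. Part (i) follows from Lemma \ref{L:ms}.

For (ii), we use $W_m(h(u)x(y))=\psi(mu^2y)W_m(h(u))$. Invariance under an open subgroup shows that $W_m(h(u))=0$ unless the finite components of $mu^2$ are bounded. Differentiating in $y$ and applying Lemma \ref{L:ms} to the derivatives shows that $W_m(h(u))/(1+|u|)$ decays faster than any power of the archimedean components of $mu^2$. We sum over $m$ by Lemma \ref{L:geom}(i).

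If $|u|^2\ll X^\eps$, then (iii) follows from Lemma \ref{L:ms}. Otherwise no nonzero $m$ satisfies $mu^2\preceq X^\eps$, since $|m|\geq1$, and (iii) follows from (ii).
\end{proof}

For $R>0$ put $g_R=h([R]^{-1/2})$, so that $H(g_R)=1/R$. Given $\phi\in\msc{A}_\kappa$ and $V\in C_c^\infty(F_S^\times)$, we define
\begin{equation} \label{D:lambda}
\lambda_X(m)=X^{1/2}\,V(m/[X])\,W_m(g_X).
\end{equation}
It is supported on $m\approx X$.

Write $V(u)=\int\widehat V(y)\psi(uy)\,dy$ and put $\phi_V(g)=\int\widehat V(y)\phi(gx(y))\,dy$. Then $\phi_V\in\msc{A}_\kappa$, and its $m$-th coefficient at $g_X$ is $V(m/[X])W_m(g_X)$. In the proofs we replace $\phi$ by $\phi_V$. Thus we may and do assume that
\begin{equation} \label{E:norm}
\lambda_X(m)=X^{1/2}W_m(g_X),\qquad\text{and hence}\qquad\sum_m|\lambda_X(m)|^2\ll X.
\end{equation}
If $V$ is replaced by $V|\cdot|^{it}$, then the level of $\phi_V$ does not change and its seminorms grow polynomially in $t$.

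For $0\ne a\in O$, orthogonality gives the identity on which both \S\ref{S:bil} and \S\ref{S:lin} are based:
\begin{equation} \label{E:Fa}
F_a(z):=\sum_{b\in O}W_{ab}(g_X)\psi(bz)=\frac1{|a|}\sum_{d\bmod a}\phi\Big(x\Big(\frac{z+d}{a}\Big)g_X\Big).
\end{equation}

\subsection{Gauss sums}
For $m\in O$ and $0\ne c\in O$, put
$$G(m,c)=\sum_{d\bmod c}\wt{\leg{d}{c}}\,\psi(md/c).$$
We use three standard properties.
\begin{enumerate}
\item[(G1)] If $c_1,c_2$ are coprime, then $G(m,c_1c_2)=\zeta\,G(m,c_1)G(m,c_2)$, where $\zeta\in\mu_n$ does not depend on $m$.
\item[(G2)] If $c$ is squarefree, then $G(m,c)=\leg{m}{c}G(1,c)$ for all $m$, and $|G(1,c)|=|c|^{1/2}$. In particular, $G(m,c)=0$ unless $m$ is prime to $c$.
\item[(G3)] One has $G(0,c)=0$ unless $cO$ is the $n$-th power of an ideal.
\end{enumerate}
Property (G2) is where the hypothesis $n\geq2$ enters. For $n=1$ the sums $G(m,c)$ are Ramanujan sums, and it fails.

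The following weak large sieve inequality is enough for us.

\begin{lm} \label{L:LS}
Let $C,M\geq1$, and let $\beta_m\in\C$ be supported on $0\ne m\preceq M$. Then
$$\sum_{|\mfr{c}|\leq C}\Big|\sum_m\beta_m\leg{m}{\mfr{c}}\Big|^2\ll(CM)^\eps\big(CM^{1/2}+M^2\big)\sum_m|\beta_m|^2.$$
\end{lm}
\begin{proof}
Majorize the sum over $\mfr{c}$ by a smooth weight and expand the square. On ideals prime to $mm'$, the function $\leg{m}{\mfr{c}}\wt{\leg{m'}{\mfr{c}}}$ is the Artin symbol of $F((m/m')^{1/n})/F$. It is a Hecke character whose conductor has norm $O(M^2)$, and it is trivial only if $m/m'\in F^{\times n}$.

If it is nontrivial, then the smooth sum over $\mfr{c}$ is $O((CM)^\eps M)$. Indeed, we move the Mellin contour to ${\rm Re}(s)=\eps$ and use the convexity bound. There are $O(M)$ values of $m$, so these pairs contribute $O((CM)^\eps M^2\sum|\beta_m|^2)$.

For a given $m$, there are $O(M^{1/2+\eps})$ values of $m'$ with $m/m'\in F^{\times n}$, by Lemma \ref{L:geom}(ii). For these we bound the sum over $\mfr{c}$ by $O(C)$.
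\end{proof}

\section{Bilinear sums} \label{S:bil}

In this section $1\ll A\ll X^{1/3}$, and we put $B=X/A$ and $C=B^{1/2}$. The goal is the following estimate.

\begin{prop} \label{P:II}
Let $\alpha_a\in\C$ satisfy $|\alpha_a|\leq1$ and be supported on squarefree $a\in\mca{N}$ with $|a|\asymp A$. Then
$$\sum_{b\in O}\Big|\sum_a\alpha_a\lambda_X(ab)\Big|^2\ll X^{1+\eps}\big(A^{1-2\kappa}+A^2B^{-1/2}\big).$$
\end{prop}

Put $\mca{F}=\sum_a\alpha_aF_a$. By \eqref{E:norm}, \eqref{E:Fa} and Parseval's identity, the left side equals $X\int_{F_S/O}|\mca{F}|^2$. By Lemma \ref{L:geom}(iii) and positivity,
\begin{equation} \label{E:Farey}
\int_{F_S/O}|\mca{F}|^2\leq\sum_{0\ne c\preceq C}\ \int_{c\beta\preceq1/C}\ \sum_{r\in(O/c)^\times}|\mca{F}(r/c+\beta)|^2\,d\beta.
\end{equation}

\subsection{The transformation at a rational point}
Fix $c$ and $\beta$ as in \eqref{E:Farey}, and put
$$t=|c|^2\Delta(\beta[B])^2/B.$$
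Since $c\preceq C$ and $c\beta[B]\preceq C$, we have $t\ll1$. Below, $e\in\mca{N}$ is prime to $c$, and $a_0\in\mca{N}$ divides $c$. Given $e$ and $a_0$, the element $a_1$ is prime to $c$ and is such that $a=ea_0a_1$ lies in the support of $\alpha$. Thus $a_1\approx A/|ea_0|$. A bar denotes an inverse modulo the relevant denominator.

\begin{lm} \label{L:transf}
For $r\in(O/c)^\times$, one has
$$\mca{F}(r/c+\beta)=\sum_{e,\,a_0}\leg{r}{a_0c}\sum_{a_1}\sum_{m\in O}\xi(e,a_0,a_1,m)\,\psi\Big(-\frac{\bar r\,e\,m\,\bar a_1}{c}\Big).$$
The coefficients $\xi$ do not depend on $r$, and they vanish unless $m$ is prime to $a_1$. They satisfy
$$\xi(e,a_0,a_1,m)\ll A^{-1}|a_0||a_1|^{1/2}\,|W_{a_0m}(h(u)k)|.$$
Here $u$ and $k$ do not depend on $m$, the element $k$ lies in a fixed compact set, and
\begin{equation} \label{E:u}
u^{-2}\preceq A,\qquad|u|^2\asymp|e|^2/(At).
\end{equation}
\end{lm}
\begin{proof}
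Take $z=r/c+\beta$ in \eqref{E:Fa}, and sort the residues $d$ by $e=\gcd(r+dc,a)$. This $e$ is prime to $c$, since $r$ is. Write $a=ea'$ and $\rho=(r+dc)/e$. As $a$ is squarefree, $\rho$ runs over the units modulo $a'c$ with $e\rho\equiv r\bmod c$.

We apply Lemma \ref{L:Kub} to the fraction $\rho/a'c$, expand in a Fourier series, and put $\sigma=-\bar\rho$. The terms with a given $e$ contribute
\begin{equation} \label{E:sig}
\frac1{|a|}\sum_{l\in O}W_l(g')\sum_{\substack{\sigma\bmod a'c\\ \sigma\equiv-e\bar r\bmod c}}\wt{\leg{\sigma}{a'c}}\,\psi\Big(\frac{l\sigma}{a'c}\Big),\qquad g'=h(a'c)^{-1}w^{-1}x(\beta/a)g_X.
\end{equation}
Note that $g'$ does not depend on $r$.

Write $a'=a_0a_1$ with $a_0=\gcd(a',c)$. Then $a_1$ is prime to $a_0c$, and the sum over $\sigma$ factors by the Chinese remainder theorem.
\begin{enumerate}
\item[$\bullet$] The factor modulo $a_1$ is $G(l\,\wt{a_0c},a_1)$. It does not depend on $r$. By (G2), it has absolute value $|a_1|^{1/2}$ if $l$ is prime to $a_1$, and it vanishes otherwise.
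\item[$\bullet$] In the factor modulo $a_0c$, the residue symbol depends only on $\sigma$ modulo $c$, because $a_0\mid c$. The sum over the $|a_0|$ lifts of $-e\bar r$ vanishes unless $l=a_0m$ with $m\in O$. In that case it equals
$$|a_0|\,\wt{\leg{-e}{a_0c}}\leg{r}{a_0c}\psi\Big(-\frac{\bar r\,e\,m\,\bar a_1}{c}\Big).$$
\end{enumerate}

It remains to decompose $g'$. One has $x(\beta/a)g_X=g_Xx(y)$ with $y=\beta[X]/a$. Let $y^\flat\in F_S^\times$ have components $y_v$ where $|y_v|_v>1$, and $1$ elsewhere. By \eqref{E:St},
$$g'=x(*)\,h(u)\,k,\qquad u=\frac{[X]^{1/2}}{a'c\,y^\flat},$$
with $k$ in a fixed compact set. Since $[X]/a\approx B$, we have $cy\preceq B/C=C$. Hence $cy^\flat\preceq C$, and $|y^\flat|\asymp\Delta(\beta[B])$. Together with $a'\approx A/|e|$, this gives \eqref{E:u}.
\end{proof}

\subsection{Proof of Proposition \ref{P:II}}
Write $\mca{F}=\mca{F}_0+\mca{F}_1$, where $\mca{F}_0$ collects the terms with $m=0$ in Lemma \ref{L:transf}. We bound the two contributions to \eqref{E:Farey} separately. Lemma \ref{L:trunc} applies, since \eqref{E:u} gives $A^{-1}\ll|u|^2\ll X$.

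\smallskip
\emph{The nonzero frequencies.} By Lemma \ref{L:trunc}(ii) and \eqref{E:u}, we may restrict to $m\preceq AX^\eps$ with a negligible error. Fix $e$ and $a_0$. There are $O(A/|ea_0|)$ values of $a_1$, so Lemma \ref{L:trunc}(iii) gives
\begin{equation} \label{E:xi}
\sum_{a_1}\sum_{m\ne0}|\xi|^2\ll X^\eps A^{-2}|a_0|^2\Big(\frac{A}{|ea_0|}\Big)^2=X^\eps|e|^{-2}.
\end{equation}

We claim that each residue class modulo $c$ equals $m\bar a_1$ for $O(X^\eps(1+A^2/|c|))$ of the pairs $(a_1,m)$ with $\xi\ne0$. Let $(a_1^*,m^*)$ be one such pair. Any other pair in the same class satisfies
$$ma_1^*-m^*a_1=cj,\qquad j\in O,\quad cj\preceq A^2X^\eps.$$
By Lemma \ref{L:geom}(i), there are $O(1+X^\eps A^2/|c|)$ values of $j$. Given $j$, the element $a_1$ is determined modulo $a_1^*$, because $m^*$ is prime to $a_1^*$. Since $a_1/a_1^*\approx1$, there are $O(1)$ choices for $a_1$, and then $m$ is determined. This proves the claim.

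Now extend the sum over $\bar r$ to all residues modulo $c$ and use orthogonality. By the claim and \eqref{E:xi},
$$\sum_{r\in(O/c)^\times}\Big|\sum_{a_1}\sum_{m\ne0}\xi\,\psi\Big(-\frac{\bar r\,e\,m\,\bar a_1}{c}\Big)\Big|^2\ll X^\eps\,\frac{|c|+A^2}{|e|^2}.$$
There are $O(X^\eps)$ values of $a_0$, and $\sum_{|e|\ll A}|e|^{-1}\ll X^\eps$. The triangle inequality in $\ell^2((O/c)^\times)$ therefore gives
$$\sum_r|\mca{F}_1(r/c+\beta)|^2\ll X^\eps(|c|+A^2).$$
The range of $\beta$ has measure $O(1/|c|C)$. By Lemma \ref{L:geom}, there are $O(C)$ values of $c$, and $\sum_c|c|^{-1}\ll X^\eps$. Hence $\mca{F}_1$ contributes $O(X^\eps(1+A^2/C))$ to \eqref{E:Farey}.

\smallskip
\emph{The zero frequency.} If $m=0$, then $a_1$ must be a unit. For each $e$ and $a_0$ there is at most one such term, and it has $|ea_0|\asymp A$. By Lemma \ref{L:trunc}(i) and \eqref{E:u}, it is
$$\ll|e|^{-1}\Big(1+\Big(\frac{|e|^2}{At}\Big)^{1/2-\kappa}\Big).$$
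We sum over $a_0\mid c$ and $|e|\ll A$, and use $t\ll1$. This gives
$$\mca{F}_0(r/c+\beta)\ll X^\eps A^{1/2-\kappa}\,t^{-1/2}.$$
Hence $\mca{F}_0$ contributes to \eqref{E:Farey}
$$\ll X^\eps A^{1-2\kappa}\sum_{0\neq c\preceq C}|c|\cdot\frac{B}{|c|^2}\int_{F_S}\Delta(\beta[B])^{-2}\,d\beta\ll X^\eps A^{1-2\kappa}.$$
Since $A^{1-2\kappa}\gg1$, this completes the proof. \qed

\begin{cor} \label{C:II}
Let $\alpha$ and $\beta$ be functions of ideals which are $O(X^\eps)$. Assume that $\alpha$ is supported on ideals of norm $\asymp A$ whose powerful part has norm at most $P$, where $1\leq P\ll A$. Then
$$\sum_{a\in\mca{N}}\sum_{b\in O}\alpha(a)\beta(b)\lambda_X(ab)\ll X^{1+\eps}\Big((P/A)^\kappa+A^{3/4}X^{-1/4}\Big).$$
\end{cor}
\begin{proof}
Fix a generator $q\in\mca{N}$ of the powerful part of $a$, and put $A_1=A/|q|$. After multiplying $b$ by a unit, we may write $ab=a'qb$, with $a'\in\mca{N}$ squarefree and $|a'|\asymp A_1$. There are $O(X/A)$ relevant values of $b$.

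We apply the Cauchy--Schwarz inequality in $b$, extend the sum from the elements $qb$ to all of $O$, and use Proposition \ref{P:II} with $A_1$ in place of $A$. The terms with this $q$ are
$$\ll X^{1+\eps}|q|^{-1/2}\big(A_1^{-\kappa}+A_1^{3/4}X^{-1/4}\big).$$
Finally, the sum of $|q|^{-1/2}$ over powerful $q$ with $|q|\leq P$ is $O(\log 2P)$.
\end{proof}

\section{Linear sums} \label{S:lin}

\begin{prop} \label{P:I}
Let $1\leq A,P\leq X$. Let $a$ run over the elements of $\mca{N}$ with $|a|\asymp A$ whose powerful part has norm at most $P$. Then
$$\sum_a\Big|\sum_{b\in O}\lambda_X(ab)\Big|\ll X^\eps\Big(AX^{1/4}+P^{1/2}A^2X^{-1/2}+P^{1/2}X^{1-\kappa}\Big).$$
\end{prop}
\begin{proof}
The inner sum is $X^{1/2}F_a(0)$. In \eqref{E:Fa}, write $d/a$ in lowest terms with denominator $c\in\mca{N}$ and apply Lemma \ref{L:Kub}. This gives
$$F_a(0)=\frac1{|a|}\sum_{c\mid a}\ \sum_{m\in O}G(m,c)\,W_m\big(h(c)^{-1}w^{-1}g_X\big).$$
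The powerful part of each $c$ has norm at most $P$, and each $c$ divides $O(A/|c|)$ of the $a$. We split the range of $c$ into dyadic pieces $|c|\asymp C$, with $C\ll A$, and put $T=C^2/X$. Since $c\approx C$, we have $h(c)^{-1}w^{-1}g_X=g_Tk_c$, with $k_c$ in a fixed compact set $\mca{K}$. It therefore suffices to show that
\begin{equation} \label{E:goal}
\frac1C\sum_{|c|\asymp C}\Big|\sum_mG(m,c)W_m(g_Tk_c)\Big|\ll X^\eps\Big(CX^{-1/4}+P^{1/2}C^2X^{-1}+P^{1/2}X^{1/2-\kappa}\Big).
\end{equation}

Consider first $m=0$. By (G3), only powerful $c$ contribute, and there are $O(P^{1/2})$ of these. One has $|G(0,c)|\leq|c|$, and $W_0(g_Tk_c)\ll X^{1/2-\kappa}$ by Lemma \ref{L:trunc}(i). This gives the last term in \eqref{E:goal}.

Now let $m\ne0$. By Lemma \ref{L:trunc}(ii), we may restrict to $m\preceq M:=TX^\eps$. We may assume $M\gg1$, since otherwise the sum is empty.

We next remove the dependence of $k_c$ on $c$. For each $c$, the truncated sum over $m$ is a smooth function of $k\in\wt{G}$, and it is invariant under a fixed open subgroup at the finite places. By the Sobolev inequality, its value at $k_c$ is bounded by the $L^1$-norms of finitely many of its derivatives on a fixed compact neighbourhood of $\mca{K}$. These derivatives are the same sums formed with $D\phi$ in place of $\phi$. We move the sum over $c$ inside the integrals and apply Lemma \ref{L:trunc}(iii). It then remains to bound
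$$\Sigma=\frac1C\sum_{|c|\asymp C}\Big|\sum_{0\ne m\preceq M}G(m,c)\beta_m\Big|,$$
where $\beta_m$ does not depend on $c$ and $\sum|\beta_m|^2\ll X^\eps$.

Write $c=c_1q$, where $q\in\mca{N}$ generates the powerful part of $c$. Put $C_1=C/|q|$ and $\beta'_m=\beta_mG(m,q)/|q|$, so that $|\beta'_m|\leq|\beta_m|$. By (G1) and (G2),
$$\Big|\sum_mG(m,c)\beta_m\Big|=|q||c_1|^{1/2}\,\Big|\sum_m\beta'_m\leg{m}{c_1}\Big|.$$
For fixed $q$, we apply the Cauchy--Schwarz inequality in $c_1$ and then Lemma \ref{L:LS}. We obtain
\begin{align*}
\Sigma&\ll\frac{X^\eps}{C}\sum_q|q|\,C_1^{1/2}\big(C_1M^{1/4}+C_1^{1/2}M\big)\\
&\ll X^\eps\sum_q\big(|q|^{-1/2}C^{1/2}M^{1/4}+M\big)\ll X^\eps\big(C^{1/2}M^{1/4}+P^{1/2}M\big).
\end{align*}
Since $M=C^2X^{-1+\eps}$, this proves \eqref{E:goal}.
\end{proof}

\section{Primes and multiplicative functions} \label{S:primes}

\subsection{Sums over primes}

\begin{thm} \label{T:main}
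Let $n\geq2$, $\phi\in\msc{A}_\kappa$ and $V\in C_c^\infty(F_S^\times)$. Put $\delta=\kappa/(6+28\kappa)$. Then
$$\sum_{m\in O}\Lambda(m)\lambda_X(m)\ll X^{1-\delta+\eps},\qquad\sum_{m\in O}\mu(m)\lambda_X(m)\ll X^{1-\delta+\eps}.$$
\end{thm}
\begin{proof}
Note that $\delta\leq1/40$ and $\delta\leq\kappa/6$. Put
$$P=X^{4\delta},\qquad E=X^{1/6-2\delta/3}.$$

Choose $Z\asymp X^{1/4}$ such that $|m|\leq Z^4$ on the support of $\lambda_X$. Let $\mu_Z$ be the restriction of $\mu$ to ideals of norm at most $Z$. On ideals of norm at most $Z^4$, Heath-Brown's identity \cite{HB} reads
$$\mu=\sum_{j=1}^4(-1)^{j-1}\binom4j\,\mu_Z^{*j}*1^{*(j-1)},\qquad\Lambda=\mu*\log.$$
We insert a smooth dyadic partition of unity in each variable. Either sum in the theorem becomes a combination of $O(X^\eps)$ sums
\begin{equation} \label{E:piece}
\sum_{m\in O}(f_1*\cdots*f_k)(m)\,\lambda_X(m),\qquad k\leq8.
\end{equation}
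Here $f_i$ is supported on ideals of norm $\asymp A_i$, with $A_i\geq1$ and $\prod A_i\asymp X$. Each $f_i$ is a smooth function of the norm, unless it involves $\mu_Z$, in which case $A_i\ll X^{1/4}$.

We shall group the factors so that $m=ab$, with $a\in\mca{N}$ and $b\in O$. In any such grouping we may discard the terms in which the powerful part of $a$ has norm greater than $P$. Indeed, the corresponding $m$ are divisible by a powerful ideal of norm greater than $P$. There are $O(XP^{-1/2})$ such $m\approx X$. By \eqref{E:norm}, the divisor bound and the Cauchy--Schwarz inequality, they contribute
$$O(X^{1+\eps}P^{-1/4})=O(X^{1-\delta+\eps}).$$

There are two cases.

First, suppose that some subproduct $A$ of the $A_i$ lies in $[E,E^2]$. Let $a$ generate the product of the corresponding ideals. Since $P\leq E$ and $E^2\leq X^{1/3}$, Corollary \ref{C:II} applies. It bounds the remaining part of \eqref{E:piece} by
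$$X^{1+\eps}\big((P/E)^\kappa+E^{3/2}X^{-1/4}\big).$$
Both terms in the parentheses equal $X^{-\delta}$. For the first, this is the relation $\kappa(1/6-14\delta/3)=\delta$, which defines $\delta$.

Second, suppose that no subproduct lies in $[E,E^2]$. Then the $A_i$ which are less than $E$ have product less than $E$. Hence some $A_i$ exceeds $E^2\geq X^{3/10}$, and this $f_i$ is a smooth function of the norm. Let $a$ generate the product of the other ideals, so that
$$|a|\asymp A\ll X^{2/3+4\delta/3}.$$
The variable $b$ runs over all of $O$ with the weight $f_i(b)$. By Mellin inversion, $f_i(b)$ is an integral of
$$|b|^{it}=|a|^{-it}X^{it}\,|m/[X]|^{it}$$
against a function of $t$ which is $O(X^\eps(1+|t|)^{-N})$ for every $N$. We apply Proposition \ref{P:I} with $V|\cdot|^{it}$ in place of $V$; its implied constant grows polynomially in $t$. This bounds the remaining part of \eqref{E:piece} by
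$$X^\eps\big(X^{11/12+4\delta/3}+X^{5/6+14\delta/3}+X^{1-\kappa+2\delta}\big).$$
The three exponents are at most $1-\delta$, because $\delta\leq1/28$, $\delta\leq1/34$ and $\delta\leq\kappa/3$ respectively.
\end{proof}

\subsection{Multiplicative functions}
The next result needs only the bilinear estimate. The argument is that of Daboussi and K\'atai \cite{Kat}.

\begin{thm} \label{T:mult}
Let $n\geq2$, $\phi\in\msc{A}_\kappa$ and $V\in C_c^\infty(F_S^\times)$. Then
$$\sum_{m\in O}f(m)\lambda_X(m)=o(X),$$
uniformly for multiplicative functions $f$ on ideals with $|f|\leq1$.
\end{thm}
\begin{proof}
Fix a small $\eta>0$. Let $\mca{P}$ be the set of prime ideals with norm in $[X^\eta,X^{1/4}]$, and let $\omega(m)$ be the number of elements of $\mca{P}$ dividing $m$. Put
$$L=\sum_{\mfr{p}\in\mca{P}}|\mfr{p}|^{-1}=\log(1/4\eta)+o(1).$$
By the Tur\'an--Kubilius inequality and Lemma \ref{L:geom}(ii), the sum of $(\omega(m)-L)^2$ over $m\approx X$ is $O(LX)$. With \eqref{E:norm}, this gives
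$$\sum_mf(m)\lambda_X(m)=\frac1L\sum_m\omega(m)f(m)\lambda_X(m)+O(L^{-1/2}X).$$

One has $\omega(m)f(m)=\sum_{\mfr{p}\mid m,\ \mfr{p}\in\mca{P}}f(\mfr{p})f(m\mfr{p}^{-1})$, unless $\mfr{p}^2\mid m$ for some $\mfr{p}\in\mca{P}$. There are $O(X^{1-\eta})$ exceptional $m$, and they contribute $O(X^{1-\eta/2+\eps})$. We split $\mca{P}$ dyadically and apply Corollary \ref{C:II} with $P=1$. The resulting bilinear sum is
$$O\big(X^{1+\eps}(X^{-\kappa\eta}+X^{-1/16})\big).$$
Thus the sum in the theorem is $O(L^{-1/2}X)+o(X)$, with an implied constant independent of $\eta$ and $f$. Now let $\eta\to0$.
\end{proof}

\section{Kubota's theta functions} \label{S:theta}

\subsection{Coefficients at primes}
In this section $n\geq3$. Then $F$ is totally complex, and the cover splits at the archimedean places. Let $\Psi:F_S^\times\to\C$ satisfy
$$\Psi(uc)=\Psi(c)\prod_{v\in S}(c,u)_v\qquad\text{for }u\in O^\times F_S^{\times n}.$$
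Put $g(m,c)=\sum_{d\bmod c}\leg{d}{c}\psi(md/c)$. Kubota's Dirichlet series is
$$D(s,m,\Psi)=\sum_{c\in\mca{N}}g(m,c)\Psi(c)|c|^{-1-s}.$$

We recall the following facts from \cite{Kub}, \cite[Chapter II]{KP} and \cite{BB}. Attached to $\Psi$ are genuine Eisenstein series $E(s)$ on $\Gamma\backslash\wt{G}$, induced from $H^{(1+s)/2}$. They have at most a simple pole at $s=1/n$. The residue $\theta$ is an automorphic form, and its constant term is $O(H^{1/2-1/2n})$. Hence $\theta\in\msc{A}_{1/2n}$.

Take the inducing section to be spherical at infinity. At the finite places of $S$, take it to be supported on the big cell and given there by a test function of the unipotent variable. Then the $m$-th coefficient of $E(s)$ at $g_X$ is
\begin{equation} \label{E:Eis}
X^{(s-1)/2}\,D(s,m,\Psi)\,J_s(m/[X]).
\end{equation}
Here $J_s$ is the product of the archimedean Jacquet integrals and the Fourier transform of the test function. For real $s>0$ the archimedean factors are $K$-Bessel functions of real order, up to nonvanishing elementary factors, so they have no zeros. We may therefore choose the test function so that $J_{1/n}$ has no zeros on a given compact subset of $F_S^\times$.

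\begin{thm} \label{T:theta}
Let $n\geq3$, and let $\tau(m,\Psi)$ be as in \eqref{E:tau}. For every $V\in C_c^\infty(F_S^\times)$, one has
$$\sum_{\pi}\tau(\pi,\Psi)V(\pi/[X])\ll X^{1-\frac1{12n+28}+\eps},$$
where $\pi$ runs over the prime elements of $O$. The same bound holds for the sum of $\mu(m)\tau(m,\Psi)V(m/[X])$ over $m\in O$. If $\mu$ is replaced by any multiplicative function bounded by $1$, then that sum is $o(X)$.
\end{thm}
\begin{proof}
Choose $\theta$ so that $j(u)=|u|^{-1/2n}J_{1/n}(u)$ has no zeros on the support of $V$. Taking residues in \eqref{E:Eis} gives
$$X^{1/2}W_m(g_X)=\tau(m,\Psi)\,j(m/[X]).$$
Thus $\tau(m,\Psi)V(m/[X])$ is the sequence $\lambda_X(m)$ attached to $\theta$ and $V/j$. For $\kappa=1/2n$ one has $\delta=1/(12n+28)$. The last two assertions now follow from Theorems \ref{T:main} and \ref{T:mult}.

For the first, we apply Theorem \ref{T:main} with the weight
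$$\frac{V(u)}{j(u)(\log X+\log|u|)}.$$
Its support and level are fixed, and its derivatives are bounded uniformly in $X$. There are $O(X^{1/2})$ proper prime powers $m\approx X$, and by \eqref{E:norm} they contribute $O(X^{3/4+\eps})$.
\end{proof}

\subsection{The signs in degree four}
Let $F=\Q(i)$, $n=4$ and $S=\{\infty,1+i\}$. For a primary prime $\pi$, let $\tilde g(\pi)=g(1,\pi)/|\pi|^{1/2}$ be the normalized quartic Gauss sum. Patterson's conjecture, as refined in \cite[Conjecture 2.11]{EP}, predicts relations of the form
\begin{equation} \label{E:Pat}
\tau(\pi,\Psi)^2=c\cdot\wt{\tilde g(\pi)}.
\end{equation}
These say nothing about which square root occurs.

\begin{cor} \label{C:quartic}
Let $\mca{C}$ be a residue class of primary elements modulo $(1+i)^N$, with $N\geq4$. Assume that \eqref{E:Pat} holds for all primes $\pi\in\mca{C}$, with a constant $c\ne0$. Then the numbers $c^{-1/2}\tau(\pi,\Psi)$, for $\pi\in\mca{C}$ ordered by norm, are equidistributed on the unit circle. In particular, $c^{-1/2}\tau(\pi,\Psi)$ is the principal square root of $\wt{\tilde g(\pi)}$ for asymptotically half of these primes.
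\end{cor}
\begin{proof}
Put $t(\pi)=c^{-1/2}\tau(\pi,\Psi)$, which has absolute value one. We may ignore the primes of degree two. For a prime of degree one, $\tilde g(\pi)^2=\pm e^{i\arg\pi}$, with a sign which depends only on $\pi$ modulo $4$; see \cite[\S2]{DDHL}. Hence for each integer $k\neq0$ we can write
$$t(\pi)^k=\pm e^{il\arg\pi}\,t(\pi)^\rho,\qquad\rho\in\{-1,0,1,2\},\quad(l,\rho)\ne(0,0),$$
with a sign which is constant on $\mca{C}$.

By Weyl's criterion, we must show that the sum of this expression over the primes in $\mca{C}$ of norm at most $X$ is $o(X/\log X)$. Since the terms are bounded, it suffices to do so with a smooth dyadic weight. For $\rho=0$ this is Hecke's equidistribution theorem. For $\rho=2$ it is Patterson's theorem on Gauss sums at primes twisted by Hecke characters \cite{Pat87}. For $\rho=\pm1$ it is Theorem \ref{T:theta} or its complex conjugate, with the angular character and the congruence condition included in $V$.
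\end{proof}

\begin{rmk}
For $n\geq5$ we have no control of the absolute values $|\tau(\pi,\Psi)|$ at primes. An asymptotic formula for $\sum_\pi|\tau(\pi,\Psi)|^2$ would require a bilinear estimate for the sequence $|\lambda_X(m)|^2$. This is not the sequence of Whittaker coefficients of a genuine function in any evident way, and the method of \S\ref{S:bil} does not apply to it.
\end{rmk}

\end{document}
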